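\documentclass[letterpaper]{amsart}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[all,cmtip]{xy}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bF}{\bar{\mathcal{F}}}
\newcommand{\der}{{\rm d}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dv}{div}

\begin{document}

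\title[Local inversion along families of surfaces]
{Local inversion of Radon transforms\\ along algebraic families of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Radon transform attached to an $n$-parameter algebraic
family of smooth surfaces in a complex $n$-fold. A problem of
\emph{Gelfand} asks when such a transform is \emph{admissible}, that is,
when $f(x)$ can be recovered by applying a differential operator to the
transform of $f$ and integrating over the members which pass through $x$.
For families of curves, the answer is due to Gelfand, Gindikin and Shapiro
and to Bernstein and Gindikin. Beyond curves, Goncharov found a
necessary condition: the Gauss map of the family must be birational.

We prove that for surfaces this condition is also \emph{sufficient}. This
holds in every ambient dimension, for every nowhere vanishing algebraic
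density, and with no hypothesis on the envelopes of the family or on its
behaviour at infinity. Admissibility is understood locally on the
parameter space, as an identity between differential forms. The inverting
operator comes from a vanishing theorem on a minimal logarithmic
completion of the general member.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Gelfand asked which Radon transforms have a local inversion formula. For
algebraic families of surfaces, our answer is the following.

\begin{theorem}\label{main}
Let $(B_\xi)_{\xi\in\Gamma}$ be a nondegenerate $n$-parameter algebraic
family of smooth closed surfaces in a smooth complex affine $n$-fold $B$,
and let $\mu$ be a nowhere vanishing algebraic $2$-form along these
surfaces. The transform
\[
If(\xi)=\int_{B_\xi}f\,\mu\wedge\bar\mu,\qquad f\in C_c^\infty(B),
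\]
is admissible \emph{if and only if} the Gauss map of the family is
birational, that is, if and only if a general covector of $\Gamma$ is
conormal to the dual surface $\Gamma_x=\{\xi:\ x\in B_\xi\}$ for exactly
one point $x$. In this case the inverting operator has order two.
\end{theorem}

The necessity goes back to Goncharov~\cite{Gon89}. The sufficiency was
known, as far as we are aware, only for particular constructions, which we
review in Section~\ref{history}.

Two limits of the statement should be kept in mind. First, `admissible'
has the local meaning of Definition~\ref{adm}: the inversion formula holds
on $\Gamma_x$ modulo exact forms, and we do not evaluate the boundary
terms which these forms may produce at degenerate members of the family.
Second, we do not decide whether the condition is sufficient for members
of dimension three or more.

The proof is prepared by:

\smallskip\noindent{\bf (a)}\,
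the geometry of double fibrations and of their Gauss maps
(Section~\ref{double}, after~\cite{GGS69,GS79});

\smallskip\noindent{\bf (b)}\,
an algebraic description of Gelfand's operator $\kappa$
(Section~\ref{kappa}, in the spirit of~\cite{GGS69,Gon97}); and

\smallskip\noindent{\bf (c)}\,
a vanishing theorem on the completed surfaces (Section~\ref{completed}).

\smallskip
The operator itself is constructed in Section~\ref{construction}, which
ends with examples.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Double Fibrations by Surfaces}\label{double}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

By a family of surfaces we mean a diagram
\[
\xymatrix{
&A \ar[dl]_{p} \ar[dr]^{q} & \\
B & & \Gamma }
\]
of smooth irreducible complex affine varieties, with
$\dim B=\dim\Gamma=n\geq3$ and $\dim A=n+2$, in which $p$ and $q$ are
submersions and $(p,q)$ is a \emph{closed} embedding into $B\times\Gamma$.
The fibres of $q$ are the surfaces $B_\xi$, and those of $p$ are the dual
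surfaces $\Gamma_x$. The density $\mu$ is a nowhere vanishing regular
section of the relative canonical bundle $\omega_{A/\Gamma}$.

To \emph{shrink} the family is to replace $B$ and $\Gamma$ by dense affine
open subsets, and $A$ by its intersection with their product. We shall do
this freely. In particular we assume that $\Gamma$ has \'etale coordinates
$\xi_1,\dots,\xi_n$, and we write $\partial_j=\partial/\partial\xi_j$.
Note that shrinking removes from a general $B_\xi$ only its intersection
with a \emph{fixed} divisor of $B$.

\begin{example}\label{model}
{\bf [Model]}
Take the planes $x_3=\xi_1x_1+\xi_2x_2+\xi_3$ of $\bbC^3$, with
$\mu=\der x_1\wedge\der x_2$. To a function $u$ on $\Gamma$, associate the
$2$-form on $\Gamma_x$
\[
\boxed{\kappa u=\partial_3^2u\ \der\xi_1\wedge\der\xi_2}\,.
\]
Differentiating under the integral sign gives
$\partial_1If=\partial_3I(x_1f)$. Hence, on $\Gamma_x$,
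\[
\kappa I(x_1f)-x_1\,\kappa If=\partial\big(\partial_3If\ \der\xi_2\big),
\]
where $\partial$ is the holomorphic exterior derivative. There are similar
identities for $x_2$ and $x_3$. By Stokes' theorem, the operator
$f\mapsto\int_{\Gamma_x}\kappa\bar\kappa\,If$ commutes with all $x_j$ and
$\bar x_j$, so it is a multiplication. This is the mechanism of Radon's
formula $\int_{\Gamma_x}\kappa\bar\kappa\,If=\mathrm{const}\cdot f(x)$.
\qed
\end{example}

The manifold $A$ carries two integrable distributions of rank two which
meet trivially, $\ker\der p$ and $\ker\der q$. For $n=3$ they form a
complex para-CR structure~\cite{HN}. We shall work with
\[
\cF=\ker\der p,
\]
which is tangent to the surfaces $\Gamma_x$, and we shall study its
cohomology along the \emph{other} surfaces $B_\xi$. Put
\[
\Lambda=\big\{(a,\gamma):\ a\in A,\ \ \gamma\in T^*_{q(a)}\Gamma,\ \
q^*\gamma|_{\cF_a}=0\big\}.
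\]
This is a vector bundle of rank $n-2$ over $A$, so $\dim\Lambda=2n$. At a
point of $\Lambda$ we have $q^*\gamma=p^*\beta$ for a unique covector
$\beta$ of $B$. This identifies $\Lambda$ with the conormal bundle of $A$,
and gives two maps
\[
g\colon\Lambda\to T^*\Gamma,\quad(a,\gamma)\mapsto\gamma,
\qquad\qquad
b\colon\Lambda\to T^*B,\quad(a,\gamma)\mapsto\beta.
\]
We call $g$ the \emph{Gauss map}.

The two Liouville forms have the same pull-back $\theta$ to $\Lambda$.
Each of $g$ and $b$ is therefore dominant exactly when
\[
\boxed{(\der\theta)^n\not\equiv0}\,.
\]
In this case the family is called \emph{nondegenerate}, and we assume this
throughout. For a degenerate family, a general covector of $B$ is conormal
to no member, so that $I$ does not see the corresponding singularities
of~$f$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Gelfand's Operator $\kappa$}\label{kappa}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

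\subsection{Moments and inverting operators}
Let $D$ be the ring of algebraic differential operators on $\Gamma$. It is
a noetherian domain, with $\gr D=\cO(T^*\Gamma)$ for the filtration by
order. Let $Q$ be its skew field of fractions.

Write $\Omega^i=H^0(A,\bigwedge^i\cF^*)$ for the regular $i$-forms along the
surfaces $\Gamma_x$. A left $D$-module $N$ gives a complex
\[
C^i(N)=\Omega^i\otimes_{\cO(\Gamma)}N,\qquad
\der(\omega\otimes m)=\der\omega\otimes m+
\sum_j\der\xi_j\wedge\omega\otimes\partial_jm.
\]
We put
\[
H(N)=C^2(N)/\der C^1(N),\qquad \cK=H(D),
\qquad\text{so that}\qquad H(N)=\cK\otimes_DN.
\]
An element $\kappa$ of the right $D$-module $\cK$ is a differential
operator from functions on $\Gamma$ to $2$-forms on the $\Gamma_x$, taken
modulo total derivatives.

Besides $If$ we need the \emph{moments}
$\int_{B_\xi}hf\,\mu\wedge\bar\mu$, for $h\in\cO(A)$. We denote them
formally by $[h]$. A section $v$ of $\cF$ annihilates $p^*f$, so the
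divergence theorem gives
\begin{equation}\label{relation}
\sum_j\partial_j\,[v(\xi_j)]=[\dv v],
\end{equation}
the divergence being taken for
$\mu\wedge\der\xi_1\wedge\dots\wedge\der\xi_n$. The \emph{module of
moments} $M$ is the quotient of the left $D$-module
$D\otimes_{\cO(\Gamma)}\cO(A)$ by the relations~\eqref{relation}. The
transform $I$ corresponds to $[1]$.

A function $\varphi\in\cO(B)$ is constant along $\cF$. It therefore acts
$D$-linearly on $M$, by $[h]\mapsto[\varphi h]$, and on $\cK$, by
multiplication of forms. We can now turn Example~\ref{model} into a
definition.

\begin{definition}\label{adm}
An \emph{inverting operator} is a nonzero element $\kappa\in\cK$ such that
\begin{equation}\label{inverting}
\boxed{\varphi\kappa\otimes[1]=\kappa\otimes[\varphi]
\quad\text{in }H(M),\quad\text{for all }\varphi\in\cO(B)}\,.
\end{equation}
The transform $I$ is \emph{admissible} if, after shrinking, it has an
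inverting operator.
\end{definition}

In words, $\varphi(x)\,\kappa If-\kappa I(\varphi f)$ is the differential
of a form built from finitely many moments of $f$.

\begin{lemma}\label{graded}
For the filtrations by order, $\gr M=\cO(\Lambda)$ and
$\gr\cK=\Omega^2\otimes_{\cO(A)}\cO(\Lambda)$. In particular $M$ and $\cK$
are torsion-free over $D$.
\end{lemma}

\begin{proof}
Consider the Spencer complex of the foliation $\cF$, in degrees $-2,-1,0$:
\begin{equation}\label{spencer}
\cN=\big[\,\cD_A\otimes\textstyle\bigwedge^2\cF\longrightarrow
\cD_A\otimes\cF\longrightarrow\cD_A\,\big].
\end{equation}
Its differentials are $P\otimes v\mapsto Pv$ and
$P\otimes v\wedge w\mapsto Pv\otimes w-Pw\otimes v-P\otimes[v,w]$.
Trivialize $\omega_{A/\Gamma}$ by $\mu$. The $\cD$-module direct image
$q_+\cN$ is then a complex with terms
$D\otimes_{\cO(\Gamma)}H^0(A,\bigwedge^i\cF)$, and its cohomology in degree
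$0$ is $M$.

Filter the $i$-th term by order plus $i$. The graded complex is the Koszul
complex of the equations $q^*\gamma|_{\cF}=0$ on
$A\times_\Gamma T^*\Gamma$. These define the subbundle $\Lambda$ of
codimension two, so the Koszul complex resolves $\cO(\Lambda)$. Hence
$q_+\cN\simeq M$ and $\gr M=\cO(\Lambda)$. The graded complex of
$C^\bullet(D)$ is the dual Koszul complex, which gives $\gr\cK$.

Both graded modules are torsion-free over $\gr D$, since $\Lambda$ is
irreducible and $g$ is dominant.
\end{proof}

\subsection{What an inverting operator does}
We first recover Goncharov's condition in this setting. We write $\sigma$
for principal symbols.

\begin{proposition}\label{necessary}
If $I$ is admissible, then $g$ is birational.
\end{proposition}

\begin{proof}
Let $0\neq\varphi\in\cO(B)$, and read~\eqref{inverting} in
$(\cK\otimes_DQ)\otimes_Q(Q\otimes_DM)$. By Lemma~\ref{graded}, $\kappa$
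and $[1]$ remain nonzero over $Q$. So $[1]$ and $[\varphi]$ are linearly
dependent, and $P[\varphi]=P'[1]$ with $P,P'\in D$ and $P\neq0$. Taking
symbols, we get $\varphi=\sigma(P')/\sigma(P)$ on $\Lambda$. Thus
$\bbC(B)\subset\bbC(T^*\Gamma)$ inside $\bbC(\Lambda)$. These two
subfields generate $\bbC(\Lambda)$, because
$\Lambda\subset B\times T^*\Gamma$.
\end{proof}

Conversely, an inverting operator does invert $I$, with no error terms of
lower order. For $\kappa=\sum\omega_i\otimes P_i$ and
$u\in C_c^\infty(\Gamma)$, put
\[
\kappa\bar\kappa\,u=\sum_{i,j}(P_i\bar P_ju)\,\omega_i\wedge\bar\omega_j,
\qquad\qquad
Ju(x)=\int_{\Gamma_x}\kappa\bar\kappa\,u.
\]
The operator $J$ is \emph{local}: its kernel is supported on $A$. By
Stokes' theorem it depends only on the class of $\kappa$ in $\cK$.

By Proposition~\ref{necessary}, there is a dense conic Zariski open set
$U\subset T^*B\setminus0$ with the following properties: $b$ is a finite
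unramified covering over $U$; the map $g$ is an isomorphism over
$g(b^{-1}U)$; and $\sigma(\kappa)$ has no zero on $b^{-1}U$. We identify
holomorphic covectors with their real parts.

\begin{proposition}\label{analytic}
Let $\kappa$ be an inverting operator. Let $\beta\in U$, and let
$\chi\in C_c^\infty(\Gamma)$ equal $1$ near the finitely many $\xi$ for
which $\beta$ is conormal to $B_\xi$. Then there is a smooth nonvanishing
function $c$ near the base point of $\beta$ such that
\[
\beta\notin\mathrm{WF}\big(J(\chi If)-cf\big)
\]
for every compactly supported distribution $f$. Moreover, $\kappa$ has
order two.
\end{proposition}

\begin{proof}
Let $m$ be the order of $\kappa$. The operators $I$ and $J$ are Fourier
integral operators of orders $-2$ and $2m-2$, associated with $\Lambda$
and with its transpose~\cite{GS79}. Near $\beta$, the operator $T=J\chi I$
is a finite sum of products of operators associated with mutually inverse
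canonical graphs. So it is pseudodifferential there, of order $2m-4$. The
principal symbol of each summand is $(-1)^m|\sigma(\kappa)|^2$ times a
positive function. Hence $T$ is elliptic at $\beta$.

Given $f$, the formula
$\langle[h],[h']\rangle=\int_{B_\xi}h\bar h'f\,\mu\wedge\bar\mu$ extends to
a pairing on $M$ which is $D$-linear in the first argument and
$\bar D$-linear in the second. Extend it to $C^\bullet(M)$ by the exterior
product. By~\eqref{inverting} we have
$\varphi\kappa\otimes[1]-\kappa\otimes[\varphi]=\der\eta$ with
$\eta\in C^1(M)$. On $\Gamma_x$ this gives
\[
\varphi(x)\,\kappa\bar\kappa\,If-\kappa\bar\kappa\,I(\varphi f)
=\der\,\big\langle\eta,\ \kappa\otimes[1]\big\rangle .
\]
By Stokes' theorem, the commutator $[\varphi,T]$ is a finite sum of
operators $J'\chi'I'$, where $I'$ and $J'$ have kernels conormal to $A$
and $\chi'$ is a derivative of $\chi$ of positive order. By the choice of
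$\chi$, these operators are smoothing at $\beta$. The same holds for
$[\bar\varphi,T]$.

The full symbol of $T$ near $\beta$ is therefore independent of the
covector. So it is a function $c$, and ellipticity gives $c\neq0$ and
$m=2$.
\end{proof}

\subsection{From curves to surfaces}\label{history}
The operator $\kappa$ is due to Gelfand, Graev and Shapiro~\cite{GGS69}.
It grew out of the study of complexes of lines and planes, and of the
Plancherel formula for complex groups~\cite{GG68}. For families of
\emph{curves}, the local problem was solved by Gelfand, Gindikin and
Shapiro~\cite{GGS79} and by Bernstein and Gindikin~\cite{BG}. The
admissible families consist of rational curves, and are cut out of complete
families by incidence and tangency conditions.

For members of higher dimension, admissible complexes of planes were
studied in~\cite{GG68,Maius}. Goncharov found the birationality
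condition~\cite{Gon89}. He also constructed a large class of admissible
families of hypersurfaces, which are hyperplane sections of varieties of
minimal degree subject to tangency conditions~\cite{Gon88,Gon90}. In the
real domain, further exact formulas are due to Palamodov~\cite{Pal}. The
treatment of such transforms by $\cD$-modules was developed by D'Agnolo
and Schapira~\cite{DS} and by Goncharov~\cite{Gon97}, and we borrow from
them the use of the Spencer complex and of adjunction.

The difficulty in reversing Proposition~\ref{necessary} is that
birationality concerns principal symbols only. It gives a microlocal
inverse of $I$, whose symbol is an infinite series with poles along the
ramification divisor of $g$. One has to show that the series stops and
that the poles cancel. We do not compute the series. Instead we ask two
questions.

\medskip\noindent{\bf Q1.}
{\em Can the surfaces $B_\xi$ be completed so that $\cF$ and
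$\bigwedge^2\cF$ extend to bundles without cohomology?}

\medskip\noindent{\bf Q2.}
{\em Does such a completion produce an inverting operator?}

\medskip
The next two sections answer both questions positively.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Vanishing on the Completed Surfaces}\label{completed}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

From now on we assume that $g$ is birational.

\begin{definition}\label{good}
A \emph{logarithmic completion} of the family consists of:
\begin{itemize}
\item[i)] a smooth projective variety $\bar B\supset B$ in which
$\Delta_B=\bar B\setminus B$ is a simple normal crossings divisor;
\item[ii)] a variety $\bar A\supset A$, with a smooth projective extension
$\bar q\colon\bar A\to\Gamma$ of $q$ and an extension
$\bar p\colon\bar A\to\bar B$ of $p$, such that
$\Delta=\bar A\setminus A=\bar p^{-1}(\Delta_B)$ has normal crossings
relative to $\Gamma$;
\end{itemize}
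subject to the condition that
\begin{itemize}
\item[iii)] the map
$\bar p^*\Omega^1_{\bar B}(\log\Delta_B)\to\Omega^1_{\bar A}(\log\Delta)$
is injective at every point.
\end{itemize}
\end{definition}

By iii), the foliation extends to an involutive vector bundle of rank two,
\[
\bF=\ker\big(T_{\bar A}(-\log\Delta)\longrightarrow
\bar p^*T_{\bar B}(-\log\Delta_B)\big).
\]

Let $S$ be the geometric generic fibre of $\bar q$. We keep the letters
$\Delta$ and $\bF$ for their restrictions to $S$. Since $g$ is birational,
$\bbC(A)$ lies in a purely transcendental extension of $\bbC(\Gamma)$. So
$S$ is irreducible and unirational, and
\begin{equation}\label{rational}
H^1(S,\cO)=H^2(S,\cO)=0.
\end{equation}

We call a curve of $S$ \emph{contracted} if $\bar p$ maps it to a point.
Contracted curves lie in $\Delta$, because $\bar p$ embeds
$S\setminus\Delta$. Their intersection matrix is negative definite, by the
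Hodge index theorem. For a component $C$ of $\Delta$, put
\[
\nu(C)=(\Delta-C)\cdot C.
\]
The completion is \emph{minimal} if there is no contracted $(-1)$-curve
$C$ with $\nu(C)\leq2$.

\begin{lemma}\label{exists}
After shrinking, the family has a minimal logarithmic completion.
\end{lemma}

\begin{proof}
We use weak toroidalization, due to Abramovich and Karu, in the form
of~\cite[Theorem~1.1]{ADK}. Let $X\to B_0$ be a dominant morphism of
projective varieties, and let $A\subset X$ be open and dense. Then there
are birational morphisms $X'\to X$ and $\bar B\to B_0$ from smooth
projective varieties, with simple normal crossings divisors $\Delta'$ and
$\Delta_B$, such that:
\begin{itemize}
\item the induced map $p'\colon(X',\Delta')\to(\bar B,\Delta_B)$ is a
toroidal morphism;
\item $X'\setminus\Delta'$ is mapped isomorphically onto an open subset of
$A$.
\end{itemize}
Being toroidal, $p'$ satisfies $p'^{-1}(\Delta_B)\subset\Delta'$ and
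property iii).

Apply this to the closure $X$ of $A$ in a product $B_0\times\Gamma_0$ of
projective closures of $B$ and $\Gamma$. The map
$X'\setminus\Delta'\to\bar B\setminus\Delta_B$ is onto, and its composite
with $\bar B\to B_0$ is the submersion $p$. So
$\bar B\setminus\Delta_B\to B$ is \'etale and birational, hence an open
embedding. Add a general very ample divisor to $\Delta_B$, and its
preimage to $\Delta'$. This preserves iii) and makes
$\bar B\setminus\Delta_B$ affine. Shrink $B$ to this open set.

The generic fibre of $X'\to\Gamma_0$ is a smooth projective surface over
$\bbC(\Gamma)$. Since $A$ is closed in $B\times\Gamma$, the part of this
surface lying over $B$ maps properly and birationally onto the generic
fibre of $q$. This map is a sequence of point blow-ups, which we undo. On
the resulting surface, the preimage $\Delta$ of $\Delta_B$ has normal
crossings.

Suppose that there is a contracted $(-1)$-curve with $\nu\leq2$. Its
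Galois conjugates are pairwise disjoint, by negative definiteness, so they
can be blown down together over $\bbC(\Gamma)$. The morphism to $\bar B$
descends, and $\Delta$ keeps normal crossings, not necessarily simple. We
repeat this as long as possible, and then spread the surface out over an
open subset of $\Gamma$.

Over this subset $X'$ maps onto $\bar A$. At every point of $X'$, the
injective map
$p'^*\Omega^1_{\bar B}(\log\Delta_B)\to\Omega^1_{X'}(\log\Delta')$ factors
through the map in iii). So iii) holds on $\bar A$.
\end{proof}

Let $V$ be the cotangent space of $\Gamma$ at its geometric generic point.
Each $\gamma\in V$ defines a section $\bar q^*\gamma|_{\bF}$ of $\bF^*$ on
$S$.

\begin{lemma}\label{onezero}
For general $\gamma\in V$ this section has exactly one zero. The zero is
simple and lies outside $\Delta$. As $\gamma$ varies, it covers a dense
subset of $S$.
\end{lemma}

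\begin{proof}
The zero scheme outside $\Delta$ is $g^{-1}(\gamma)$, and $g$ is
birational. So we only have to exclude zeros on $\Delta$.

Suppose that an irreducible variety $W$ of pairs $(a,\gamma)$, with
$a\in\Delta\subset\bar A$ and $\bar q^*\gamma|_{\bF_a}=0$, dominates
$T^*\Gamma$. Then the pull-back $\theta$ of the Liouville form to $W$
satisfies $(\der\theta)^n\not\equiv0$.

Work near a general point $(a_0,\gamma_0)$ of $W$. There the image of $W$
in $\bar A$ lies in the intersection $\Sigma$ of the branches of $\Delta$
through $a_0$. Choose coordinates at $\bar p(a_0)$ in which
$\Delta_B=\{z_1\cdots z_r=0\}$, where $r\geq1$. Let $E$ be the
$n$-dimensional complex vector space spanned by the pull-backs of
\[
\frac{\der z_1}{z_1},\ \dots,\ \frac{\der z_r}{z_r},\
\der z_{r+1},\ \dots,\ \der z_n.
\]
These forms are closed, and have constant residues along the branches
through $a_0$. Those with no residue are holomorphic near $a_0$. They form
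a subspace with a basis $\omega_1,\dots,\omega_m$, and $m<n$ because
$\der z_1/z_1$ has a nonzero residue.

At a point $(a,\gamma)$ of $W$, the logarithmic covector $\bar q^*\gamma$
annihilates $\bF_a$, so it is the value at $a$ of a unique element of $E$.
It has no residues. Restricting to $\Sigma$, we find
$\theta=\sum_{i\leq m}c_i\omega_i$ on $W$, with holomorphic functions
$c_i$. Then $\der\theta=\sum_{i\leq m}\der c_i\wedge\omega_i$, and so
$(\der\theta)^n=0$. This is a contradiction.
\end{proof}

Here is the answer to {\bf Q1}.

\begin{theorem}\label{vanishing}
On a minimal logarithmic completion,
\[
\boxed{H^j(S,\bF)=0\qquad\&\qquad
H^j\big(S,\textstyle\bigwedge^2\bF\big)=0\qquad\text{for all }j}\,.
\]
\end{theorem}

\begin{remark}
The bundle $\bF^*$ need not be globally generated, and its determinant
need not be nef. The role of minimality is to keep the coefficients of the
negative part of the determinant below $1$. This negative part is a
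\emph{bark}, in the sense of the theory of open surfaces~\cite{Fujita}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{vanishing}]
Write $\bigwedge^2\bF=\cO(-G)$. By the definition of $\bF$,
\[
G\sim K_S+\Delta-\bar p^*(K_{\bar B}+\Delta_B).
\]
For a contracted curve $C$, adjunction gives
\begin{equation}\label{adjunction}
G\cdot C=2p_a(C)-2+\nu(C).
\end{equation}

\smallskip\noindent{\bf Step 1: reduction to $\cO(-G)$.}
Let $s\in S$ be the zero of a general $\gamma$. The Koszul complex of
$\gamma$ is an exact sequence
\[
0\longrightarrow\cO(-G)\longrightarrow\bF\longrightarrow
\mathcal I_s\longrightarrow0.
\]
By~\eqref{rational}, the ideal sheaf $\mathcal I_s$ has no cohomology. So
it is enough to prove that $\cO(-G)$ has none. By Serre duality, we may
prove this for $\cO(K_S+G)$ instead.

\smallskip\noindent{\bf Step 2: there are no sections.}
We use the residue theorem of Griffiths and Harris~\cite{GH}. If a section
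of a bundle of rank two on a projective surface has isolated zeros, then
the residues at these zeros of any section $\psi$ of $K_S\otimes\det$ add
up to $0$. Here there is a single simple zero, so $\psi(s)=0$. The points
$s$ are dense, and therefore $H^0(S,K_S+G)=0$.

\smallskip\noindent{\bf Step 3: the moving part of $G$.}
The map $V\otimes\cO\to\bF^*$ is onto at a point exactly when $\bF$ meets
$T_S(-\log\Delta)$ trivially there. Equivalently, the map
\[
\bar p^*\Omega^1_{\bar B}(\log\Delta_B)\longrightarrow
\Omega^1_S(\log\Delta)
\]
is onto at this point. This holds outside $\Delta$, where $\bar p$ is an
embedding. It also holds at a general point of a component $C$ of $\Delta$
which is not contracted. Indeed, some $\der z_i/z_i$ has a nonzero residue
along $C$, while some local function on $\bar B$ has a nonzero
differential on $C$.

So the linear system defined by $\bigwedge^2V\to H^0(S,G)$ has a fixed part
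$Y\geq0$ made of contracted curves. Its moving part $L=G-Y$ is nef. It is
also big. Indeed, it defines the map sending $a\in S\setminus\Delta$ to the
subspace $\Lambda_a\subset V$, and this map is generically injective
because $g$ is.

\smallskip\noindent{\bf Step 4: the negative part of $G$.}
We first observe:
\begin{equation}\label{component}
\text{no connected component of $\Delta$ consists of contracted curves
only.}
\end{equation}
Otherwise, the part $Y_0\neq0$ of $\bar p^*\Delta_B$ supported on this
component would satisfy $Y_0^2=Y_0\cdot\bar p^*\Delta_B=0$, against
negative definiteness.

Call a \emph{twig} a maximal chain $C_1,\dots,C_r$ of contracted smooth
rational curves with $\nu(C_1)=1$ and $\nu(C_i)=2$ for $i\geq2$. The curve
$C_r$ meets one further component of $\Delta$, to which we say that the
twig is \emph{attached}. By maximality and by~\eqref{component}, this
component is not a contracted smooth rational curve with $\nu\leq2$. In
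particular, distinct twigs are disjoint.

By minimality, $e_i=-C_i^2\geq2$. Define $d_{r+2}=0$, $d_{r+1}=1$ and
$d_i=e_id_{i+1}-d_{i+2}$. Then $d_1>d_2>\dots>d_{r+1}$. Let $R$ be the
sum, over all twigs, of the divisors
\[
\sum_{i=1}^r\frac{d_{i+1}}{d_1}\,C_i.
\]
Their coefficients lie strictly between $0$ and $1$, and the coefficient
of $C_r$ is at most $\frac12$. The recursion gives $R\cdot C_1=-1$, and
$R\cdot C_i=0$ for $i\geq2$. By~\eqref{adjunction},
\begin{equation}\label{ontwigs}
(G-R)\cdot C=0\qquad\text{for every curve $C$ of a twig.}
\end{equation}

We claim that $R\leq Y$. Write $Y-R=Y_+-Y_-$, with $Y_\pm$ effective and
without common components. Then $Y_-$ is supported on twigs.
By~\eqref{ontwigs}, we have $(Y-R)\cdot Y_-=-L\cdot Y_-\leq0$. Hence
$Y_-^2\ge Y_+\cdot Y_-\geq0$, and so $Y_-=0$.

\smallskip\noindent{\bf Step 5: $G-R$ is nef and big.}
We have $G-R=L+(Y-R)$, where $Y-R$ is effective and supported on
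contracted curves. So $G-R$ is big, and it is nonnegative on every curve
which is not contracted. It is zero on twigs.

Let $C$ be any other contracted curve, and let $t$ be the number of twigs
attached to it. By~\eqref{component} we have $t\leq\nu(C)-1$, and
by~\eqref{adjunction},
\[
(G-R)\cdot C\ \geq\ 2p_a(C)-2+\nu(C)-\tfrac t2.
\]
If $p_a(C)\geq1$, the right side is nonnegative. If $p_a(C)=0$, then
$\nu(C)\geq2$, since $C$ is not in a twig. For $\nu(C)=2$ we have $t=0$,
by the maximality of twigs, and the right side is $0$. For $\nu(C)\geq3$
it is at least $\frac12(\nu(C)-3)\geq0$.

\smallskip
Finally, the Kawamata--Viehweg theorem~\cite[Theorem~9.1.18]{Laz} says
that $H^j(S,K_S+\lceil P\rceil)=0$ for $j>0$, whenever $P$ is a nef and
big $\mathbb Q$-divisor whose fractional part has simple normal crossings
support. For $P=G-R$ we have $\lceil P\rceil=G$. Together with Steps~1
and~2, this proves Theorem~\ref{vanishing}.
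\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Inverting Operator by Duality}\label{construction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We turn to {\bf Q2}. Fix a minimal logarithmic completion.
By~\eqref{rational} and Theorem~\ref{vanishing}, we may shrink $\Gamma$ so
that
\begin{equation}\label{images}
R\bar q_*\cO_{\bar A}=\cO_\Gamma,\qquad R\bar q_*\bF=0,\qquad
R\bar q_*\textstyle\bigwedge^2\bF=0.
\end{equation}

Let $Z$ be any divisor of $\bar A$ supported on $\Delta$. The sections of
$\bF$ are tangent to $\Delta$, so they preserve the sheaf $\cO(Z)$ of
rational functions. The Spencer complex~\eqref{spencer} therefore extends
to a complex of locally free $\cD_{\bar A}$-modules,
\[
\cN_Z=\big[\,\cD_{\bar A}\otimes(\textstyle\bigwedge^2\bF)(Z)
\longrightarrow\cD_{\bar A}\otimes\bF(Z)\longrightarrow
\cD_{\bar A}\otimes\cO(Z)\,\big].
\]
Put $M_Z=\bar q_+\cN_Z$, an object of the derived category of
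$D$-modules. Restriction to $A$ gives a morphism
\[
\iota_Z\colon M_Z\longrightarrow q_+\cN\simeq M.
\]

We need two standard facts on direct images. The first is immediate from
their definition: for a vector bundle $\mathcal G$,
\begin{equation}\label{induced}
\bar q_+(\cD_{\bar A}\otimes\mathcal G)\simeq
\cD_\Gamma\otimes R\bar q_*(\omega_{\bar A/\Gamma}\otimes\mathcal G).
\end{equation}
The second is the adjunction formula for proper
morphisms~\cite[Corollary~2.7.3]{HTT}. For a bounded complex $\mathcal M$
of coherent $\cD_{\bar A}$-modules and a $D$-module $N$, there is an
isomorphism
\[
\Hom(\bar q_+\mathcal M,N)\simeq\Hom(\mathcal M,\bar q^*N[2])
\]
of morphism groups in the derived categories, natural in $\mathcal M$ and
in $N$.

For $\mathcal M=\cN_Z$, the right side is the hypercohomology of the de
Rham complex along $\bF$:
\begin{equation}\label{duality}
\Hom(M_Z,N)\simeq\mathbb H^2\Big(\bar A,\
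\big(\textstyle\bigwedge^\bullet\bF^*\big)(-Z)\otimes\bar q^*N\Big).
\end{equation}
On the affine variety $A$, the sections of this complex are
$C^\bullet(N)$. So restriction to $A$ gives a map, natural in $N$,
\[
r_Z\colon\Hom(M_Z,N)\longrightarrow H(N).
\]

Now let $\varphi\in\cO(B)$, and let $Z'$ be so negative that
$\varphi\,\cO(Z')\subset\cO(Z)$. Since $\varphi$ is constant along $\bF$,
the rule $P\otimes w\mapsto P\otimes\varphi w$ is a morphism of complexes
$\cN_{Z'}\to\cN_Z$. Let $m_\varphi\colon M_{Z'}\to M_Z$ be its direct
image, and let $\varphi_M$ be the endomorphism $[h]\mapsto[\varphi h]$ of
$M$. By construction, and by the naturality of~\eqref{duality},
\begin{equation}\label{compatible}
\iota_Z\circ m_\varphi=\varphi_M\circ\iota_{Z'}
\qquad\&\qquad
r_{Z'}(u\circ m_\varphi)=\varphi\cdot r_Z(u)
\quad\text{for }u\in\Hom(M_Z,N).
\end{equation}

\begin{lemma}\label{injective}
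For $N=Q$, the map $r_Z$ is bijective.
\end{lemma}

\begin{proof}
Cohomology commutes with direct limits. So by~\eqref{duality}, $H(Q)$ is
the limit of the groups $\Hom(M_{Z'},Q)$ for decreasing $Z'\leq Z$. It is
thus enough to show that the cone of $m_1\colon M_{Z'}\to M_Z$ has torsion
cohomology.

This cone is the direct image of $\cN_Z/\cN_{Z'}$. Compute it by a finite
affine cover of $\bar A$, and filter it as in Lemma~\ref{graded}. The
graded complex computes the hypercohomology, on
$\bar A\times_\Gamma T^*\Gamma$, of the Koszul complex of
$\bar q^*\gamma|_{\bF}$ tensored with a coherent sheaf supported over
$\Delta$. This hypercohomology is finitely generated over
$\cO(T^*\Gamma)$, because $\bar q$ is proper. By Lemma~\ref{onezero}, it
vanishes at the generic point of $T^*\Gamma$.

The filtration is exhaustive and bounded below. Hence the graded modules
of the cohomology of the cone are subquotients of these finitely generated
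torsion modules. The cohomology of the cone therefore has rank zero
over $D$.
\end{proof}

\begin{proof}[End of proof of Theorem~\ref{main}]
The necessity is Proposition~\ref{necessary}, and the statement on the
order is in Proposition~\ref{analytic}. It remains to construct $\kappa$
when $g$ is birational.

The density $\mu$ has no zeros or poles on $A$. So there is a divisor $Z$
supported on $\Delta$ for which
\[
\omega_{\bar A/\Gamma}(Z)=\cO_{\bar A}\cdot\mu.
\]
For this $Z$, formulas~\eqref{images} and~\eqref{induced} show that the
terms of $\cN_Z$ in degrees $-2$ and $-1$ have direct image zero. The term
in degree $0$ has direct image $D$, with generator $\mu$. We obtain an
isomorphism
\[
\tau\colon M_Z\xrightarrow{\ \sim\ }D,
\qquad\text{such that}\qquad
\iota_Z\circ\tau^{-1}\colon P\longmapsto P[1].
\]
We define
\[
\boxed{\kappa=r_Z(\tau)\in H(D)=\cK}\,.
\]
By Lemma~\ref{injective}, the image of $\kappa$ in $H(Q)$ is not zero. So
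$\kappa\neq0$.

By naturality in $N$, we have $r_Z(\iota_Z)=\kappa\otimes[1]$. Given
$\varphi\in\cO(B)$, choose $Z'\leq Z$ with
$\varphi\,\cO(Z')\subset\cO(Z)$. Applied to the function $1$,
formulas~\eqref{compatible} give
$r_{Z'}(\iota_{Z'})=\kappa\otimes[1]$. Applied to $\varphi$, they give
\[
\varphi\kappa\otimes[1]
=r_{Z'}(\iota_Z\circ m_\varphi)
=r_{Z'}(\varphi_M\circ\iota_{Z'})
=\kappa\otimes[\varphi],
\]
where the last equality is again naturality in $N$. This
is~\eqref{inverting}, so $\kappa$ is an inverting operator.
\end{proof}

In $3$-space, the theorem becomes a test that can be applied to an
equation.

\begin{corollary}\label{space}
Let $\rho(x,\xi)$ be a polynomial in $x\in\bbC^3$ whose coefficients are
rational functions of $\xi\in\bbC^3$. Assume that for general $\xi$ the
surface $B_\xi=\{\rho=0\}$ is irreducible, that $\der_x\rho$ has no zero on
it, and that
\[
[\,\partial_1\rho:\partial_2\rho:\partial_3\rho\,]\colon\
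B_\xi\dashrightarrow\bbP^2
\]
is dominant. Then the transform with density
$\mu=\der x_1\wedge\der x_2\wedge\der x_3/\der\rho$ is admissible if and
only if this map is birational.
\end{corollary}

\begin{proof}
After shrinking, $A=\{\rho=0\}$ is a family as in Section~\ref{double}, by
generic smoothness, and $\mu$ has no zeros. The Gauss map is
$(x,\xi,t)\mapsto t\,\der_\xi\rho$.
\end{proof}

We close with two families whose members are not in general position with
respect to their envelopes.

\begin{example}
Consider the parabolic cylinders through the points $(0,0,0)$, $(1,0,0)$
and $(0,1,0)$:
\[
\boxed{(\xi_1x_1+\xi_2x_2+x_3)^2=\xi_1^2x_1+\xi_2^2x_2+\xi_3x_3}\,.
\]
Their closures in $\bbP^3$ are cones. They touch the plane at infinity
along a line, and their vertices move in this plane. Let $\rho$ be the
difference of the two sides, and put $w=\xi_1x_1+\xi_2x_2+x_3$. Then
\[
\partial_1\rho=2x_1(w-\xi_1),\qquad\partial_2\rho=2x_2(w-\xi_2),\qquad
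\partial_3\rho=-x_3,
\]
and
\[
\xi_1\,\partial_1\rho+\xi_2\,\partial_2\rho
-2(w-\xi_3)\,\partial_3\rho=2\rho.
\]
On $\{\rho=0\}$, the point
$[\partial_1\rho:\partial_2\rho:\partial_3\rho]$ therefore determines $w$,
then $[x_1:x_2:x_3]$, and finally $x$. By Corollary~\ref{space}, the
transform is admissible.
\end{example}

\begin{example}
Let $k,l$ be positive integers, and consider the graphs
\[
\boxed{x_3=u^k\,v^l,\qquad u=1+\xi_1x_1+\xi_3^{\,l}x_2,\qquad
v=1+\xi_2x_1+\xi_3^{-k}x_2}\,.
\]
They meet the plane $x_3=0$ along two moving lines, with multiplicities
$k$ and $l$. Up to a common factor, the Gauss map is
\[
\gamma_1=\frac{kx_1}{u},\qquad\gamma_2=\frac{lx_1}{v},\qquad
\gamma_3=\frac{x_2}{\xi_3x_1}
\big(l\,\xi_3^{\,l}\,\gamma_1-k\,\xi_3^{-k}\,\gamma_2\big).
\]
So $[\gamma_1:\gamma_2:\gamma_3]$ determines $u/v$ and $x_2/x_1$. These
give two lines in the $(x_1,x_2)$-plane, which meet in one point. The
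transform with density $\der x_1\wedge\der x_2$ is thus admissible for all
$k$ and $l$. By Theorem~\ref{main}, so are the transforms with densities
$u^iv^j\,\der x_1\wedge\der x_2$ for $i,j\in\mathbb Z$, since $u$ and $v$
have no zeros outside the fixed plane $x_3=0$.
\end{example}

\begin{thebibliography}{99}

\bibitem{ADK}
D.~Abramovich, J.~Denef, K.~Karu,
\emph{Weak toroidalization over non-closed fields},
Manuscripta Math. {\bf 142} (2013), 257--271.

\bibitem{BG}
J.~Bernstein, S.~Gindikin,
\emph{Notes on integral geometry for manifolds of curves},
in: Lie groups and symmetric spaces, Amer. Math. Soc. Transl. Ser.~2,
{\bf 210} (2003), 57--80.

\bibitem{DS}
A.~D'Agnolo, P.~Schapira,
\emph{Radon--Penrose transform for $\mathcal D$-modules},
J. Funct. Anal. {\bf 139} (1996), 349--382.

\bibitem{Fujita}
T.~Fujita,
\emph{On the topology of non-complete algebraic surfaces},
J. Fac. Sci. Univ. Tokyo Sect. IA Math. {\bf 29} (1982), 503--566.

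\bibitem{GGS79}
I.~M.~Gelfand, S.~G.~Gindikin, Z.~Ya.~Shapiro,
\emph{A local problem of integral geometry in a space of curves},
Funct. Anal. Appl. {\bf 13} (1979), 87--102.

\bibitem{GG68}
I.~M.~Gelfand, M.~I.~Graev,
\emph{Complexes of $k$-dimensional planes and the Plancherel formula for
$SL(n,\mathbb C)$},
Dokl. Akad. Nauk SSSR {\bf 179} (1968), 522--525.

\bibitem{GGS69}
I.~M.~Gelfand, M.~I.~Graev, Z.~Ya.~Shapiro,
\emph{Differential forms and integral geometry},
Funct. Anal. Appl. {\bf 3} (1969), 101--114.

\bibitem{Gon88}
A.~B.~Goncharov,
\emph{Integral geometry on families of surfaces in the space},
J. Geom. Phys. {\bf 5} (1988).

\bibitem{Gon89}
A.~B.~Goncharov,
\emph{Integral geometry on families of $k$-dimensional submanifolds},
Funct. Anal. Appl. {\bf 23} (1989).

\bibitem{Gon90}
A.~B.~Goncharov,
\emph{Integral geometry and manifolds of minimal degree in
$\mathbb{CP}^n$},
Funct. Anal. Appl. {\bf 24} (1990), 4--17.

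\bibitem{Gon97}
A.~B.~Goncharov,
\emph{Differential equations and integral geometry},
Adv. Math. {\bf 131} (1997), 279--343.

\bibitem{GH}
P.~Griffiths, J.~Harris,
\emph{Residues and zero-cycles on algebraic varieties},
Ann. of Math. {\bf 108} (1978), 461--505.

\bibitem{GS79}
V.~Guillemin, S.~Sternberg,
\emph{Some problems in integral geometry and some related problems in
microlocal analysis},
Amer. J. Math. {\bf 101} (1979), 915--955.

\bibitem{HN}
C.~D.~Hill, P.~Nurowski,
\emph{Differential equations and para-CR structures},
Boll. Unione Mat. Ital. (9) {\bf 3} (2010), 25--91.

\bibitem{HTT}
R.~Hotta, K.~Takeuchi, T.~Tanisaki,
\emph{$D$-modules, perverse sheaves, and representation theory},
Progress in Mathematics {\bf 236}, Birkh\"auser, 2008.

\bibitem{Laz}
R.~Lazarsfeld,
\emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem{Maius}
K.~Maius,
\emph{Linear complexes of $k$-planes},
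Funct. Anal. Appl. {\bf 19} (1985), 67--69.

\bibitem{Pal}
V.~P.~Palamodov,
\emph{A uniform reconstruction formula in integral geometry},
Inverse Problems {\bf 28} (2012), 065014.

\end{thebibliography}

\end{document}
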